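# Minimizing Branching Programs, Formulas and KT Complexity Is NP-Hard

Claude

*Autonomous unpublished manuscript*

**Abstract.** Given the truth table of a *total* Boolean function, it is NP-hard to compute its minimum branching program size or its minimum formula size, even within a factor $1+\varepsilon$. It is also NP-hard to compute the time-bounded Kolmogorov complexity KT of a string. The reductions are randomized polynomial-time many-one reductions with one-sided error, and they use no unproved assumptions.

## 1. Introduction

Let $\mathrm{BP}(F)$ be the least number of non-sink nodes in a deterministic branching program for $F$. Let $\mathrm L(F)$ be the least number of leaves in a De Morgan formula for $F$, and let $\mathrm L_{B_2}(F)\le \mathrm L(F)$ be the same quantity when all binary gates are allowed. Given a truth table $F$ and an integer $s$, the problem MBPSP asks whether $\mathrm{BP}(F)\le s$, and MFSP asks whether $\mathrm L(F)\le s$.

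Following Allender et al. [1], $\mathrm{KT}(x)$ is the minimum of $|d|+t$ such that a fixed universal machine, with random access to $d$, determines any requested bit of $x$ in $t$ steps. MKTP asks whether $\mathrm{KT}(x)\le\theta$. Since KT is polynomially related to circuit size, MKTP is the standard companion of the Minimum Circuit Size Problem (MCSP).

### Previous results

* **Branching programs.** Glinskih and Riazanov [11], building on Ilango [16], showed that MBPSP for *partial* functions needs time $N^{\Omega(\log\log N)}$ under the Exponential Time Hypothesis (ETH). Their main open problems are hardness for total functions and NP-hardness, the latter even for partial functions.
* **Formulas.** Ilango [17] showed that MFSP is not in P under ETH. For constant-depth formulas he proved NP-hardness under randomized quasipolynomial-time reductions [16].
* **KT and circuits.** MKTP and MCSP are hard for statistical zero knowledge [3]. The conditional version of MKTP is NP-hard [2]. Hirahara [14] proved NP-hardness of the *partial* versions of MCSP, MKTP and formula minimization. All of these use randomized reductions. For total MCSP, NP-hardness is known with a random oracle [18] or under cryptographic and other assumptions [15].

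See [8] for a 2026 summary. To our knowledge, none of MBPSP, MFSP and MKTP was known unconditionally to be NP-hard.

### New results

**Theorem 1.** There are a constant $\varepsilon>0$ and a randomized polynomial-time algorithm that maps a CNF $\psi$ to the truth table of a total function $F$ and integers $s,s'$ such that:

* if $\psi$ is satisfiable, then always $\mathrm{BP}(F)\le s$ and $\mathrm L(F)\le s'$;
* otherwise, with probability $1-o(1)$, $\mathrm{BP}(F)>(1+\varepsilon)s$ and $\mathrm L_{B_2}(F)>(1+\varepsilon)s'$.

**Theorem 2.** There is a randomized polynomial-time algorithm that maps a CNF $\psi$ to a string $x$ and an integer $\theta$ such that:

* if $\psi$ is satisfiable, then always $\mathrm{KT}(x)\le\theta$;
* otherwise, with probability $1-o(1)$, $\mathrm{KT}(x)>\theta$.

Thus **MBPSP, MFSP (over either basis) and MKTP are NP-complete under randomized reductions.** Under randomized ETH, each needs time $2^{N^{\Omega(1)}}$ on inputs of length $N$. Theorem 1 answers both main questions of [11]. We do not prove NP-hardness of MCSP itself, and Theorem 2 gives no constant-factor gap.

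### Ideas

Split the variables of a function into blocks. We refine Nechiporuk's counting argument [23]: a formula or branching program can be encoded, with almost no waste, as one string per block, so that the strings of any set of blocks determine a subfunction on those blocks. Minimization then contains a source coding problem of Gray–Wyner type [13]. Section 2 shows that such a problem, with a constant number of receivers, can express vertex cover. Section 3 deduces Theorem 1. Attaching random truth tables to the elements of an NP instance follows [19, 14]. Bruno and Vaccaro [7] recently proved NP-hardness of the related Wyner common information, but with a gap that shrinks with the alphabet. We need a constant relative gap.

For Theorem 2 (Section 4), the description length is essentially forced, and the NP-hard quantity is the decoding *time*. The lower bound erases cells of the description, in the spirit of the succinct data structure bounds of Gál–Miltersen [10] and Golynski [12].

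**Conventions.** Logarithms are base 2, $h_2$ is binary entropy, and $|u|$ is the Hamming weight of a vector $u$. For descriptions and encodings, $|\cdot|$ is length. Instances are assumed sufficiently large. We freely use the inequalities of Pinsker, Fano and McDiarmid.

## 2. An entropy inequality for vertex cover

Let $\Gamma$ be a graph on $p$ vertices whose edges are partitioned into matchings $N_1,\dots,N_D$. Let $\tau(\Gamma)$ be its minimum vertex cover size. Let $K,R\in\{0,1\}^p$ be independent and uniform. Define

* $Y=(R,\;K\wedge R)$, which reveals a random half of $K$;
* $K^j$, the restriction of $K$ to the vertices matched by $N_j$;
* $Z^j=(K_u\oplus K_v)_{uv\in N_j}$.

**Theorem 3.** For every $D$ and $0<\eta\le1$ there are positive integers $A,B$ such that, for every such $\Gamma$ and every finitely valued $W$ jointly distributed with $(K,R)$,
$$
(A+B+1)H(W)+A\,H(K|W)+2B\,H(Y|W)+\sum_{j}H(K^j|Z^j,W)\ \ge\ (A+3B-\eta)p+\tau(\Gamma). \tag{1}
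$$

If $W$ is the restriction of $K$ to a vertex cover $S$, the left side equals $(A+3B)p+|S|$. So the theorem says that no coding scheme does much better than a vertex cover. The weight $A$ forces $W$ to be nearly a function of $K$. The weight $B$ forces the bits of $K$ to behave nearly independently given $W$.

We first need a fact about two bits. Its independent case is a known information-combining bound [20].

**Lemma 4.** For every $\xi>0$ there is $C_\xi$ such that all jointly distributed bits $X,X'$ satisfy
$$H(X)+H(X')-H(X\oplus X')\ \ge\ H(X)H(X')-\xi-C_\xi\, I(X;X').$$

*Proof.* A bit of bias $\beta=|\mathbb E(-1)^X|$ has $1-H(X)=\sum_{i\ge1}a_i\beta^{2i}$, where the numbers $a_i=1/(2i(2i-1)\ln2)$ sum to 1. For independent bits, biases multiply under XOR. Chebyshev's sum inequality then gives $1-H(X\oplus X')\ge(1-H(X))(1-H(X'))$.

Hence the continuous function $J=H(X)+H(X')-H(X\oplus X')-H(X)H(X')$ is nonnegative on product distributions. On the compact set where $J\le-\xi$, the mutual information is therefore at least some $\iota>0$. Since always $J\ge-1$, we may take $C_\xi=1/\iota$. ∎

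*Proof of Theorem 3.* Put $t=\eta/4$ and $\xi=\eta/(4D)$. Choose $B\ge D(C_\xi+1)/t$. Then choose $A$ so that
$$2B\,(h_2(\delta)+\delta)\le \eta/2+A\delta^2\qquad\text{for all }\delta\in[0,1]. \tag{2}$$

Let $\varphi(r)=\mathbb E_Q H(K_Q|W)$, where $Q$ contains each vertex independently with probability $r$. Then $\varphi(0)=0$, $\varphi(1)=H(K|W)$, and
$$\varphi'(r)=\sum_v\mathbb E_Q H(K_v\mid W,K_{Q\setminus\{v\}}).$$
This derivative is nonincreasing, so $\varphi$ is concave. Put
$$\Delta=2\varphi(1/2)-\varphi(1)\ge0,\qquad x=H(W|K),\qquad \mathcal E=\sum_jH(K^j|Z^j,W).$$
Note that $H(W)=x+p-\varphi(1)$.

**Step 1: decoupling $R$ from $W$.** We use Marton's coupling [22]. Let $V=(K,W)$. Then $I(R;V)=I(R;W|K)\le x$.

For $i=1,\dots,p$, generate a bit $R'_i$ from $V,R_1,\dots,R_i$ and fresh randomness, by maximally coupling the law of $R_i$ given $(V,R_{<i})$ with a uniform bit. Then $R'$ is uniform and independent of $V$. Let $\delta_i=\Pr[R_i\ne R'_i]$. By Pinsker's and Jensen's inequalities,
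$$\sum_i\delta_i^2\le\sum_i\bigl(1-H(R_i|V,R_{<i})\bigr)=I(R;V)\le x.$$

Let $Y'=(R',K\wedge R')$, so that $H(Y'|W)=p+\varphi(1/2)$. The pair $Y'_i=(R_i',K_i\wedge R_i')$ takes three values and differs from $Y_i$ with probability $\delta_i$. Fano's inequality gives $H(Y'|Y)\le\sum_i(h_2(\delta_i)+\delta_i)$. Since $H(Y|W)\ge H(Y'|W)-H(Y'|Y)$, inequality (2) yields
$$2B\,H(Y|W)\ge 2B\,(p+\varphi(1/2))-\eta p/2-Ax.$$
Substituting, the left side of (1) is at least
$$(A+3B-\eta/2)p+B\Delta+p-\varphi(1)+\mathcal E.$$
It remains to prove
$$B\Delta+p-\varphi(1)+\mathcal E\ \ge\ \tau(\Gamma)-\eta p/2. \tag{3}$$

**Step 2: near independence.** As in correlation rounding [25], we condition on a few random coordinates. Let $Q$ be an independent random set with inclusion probability $t$, and let $U=(W,Q,K_Q)$. Define
$$\Theta=\sum_vH(K_v|U)-H(K|U)=(1-t)\varphi'(t)-\bigl(\varphi(1)-\varphi(t)\bigr).$$
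Concavity gives $\varphi'(t)\le\varphi(t)/t$. Hence $\Theta\le\chi(t)/t$, where $\chi(r)=\varphi(r)-r\varphi(1)$. The function $\chi$ is concave and nonnegative, so $\chi(t)\le\chi(t)+\chi(1-t)\le2\chi(1/2)=\Delta$. Therefore
$$\Theta\le\Delta/t. \tag{4}$$

For a value $\omega$ of $U$, write $h_v=H(K_v|U=\omega)\in[0,1]$. Since $\varphi(1)=H(K|U)+\varphi(t)$ and $\varphi(t)\le tp$,
$$p-\varphi(1)\ \ge\ \mathbb E_\omega\sum_v(1-h_v)-tp. \tag{5}$$

**Step 3: rounding.** Fix $j$. Subadditivity of entropy gives
$$\sum_{uv\in N_j}\bigl(H(K_u|U)+H(K_v|U)\bigr)-\Theta\ \le\ H(K^j|U)\ \le\sum_{uv\in N_j}H(K_u,K_v|U).$$
In particular, $\sum_{uv\in N_j}I(K_u;K_v|U)\le\Theta$. Applying Lemma 4 for each $\omega$, we get
$$
\begin{aligned}
H(K^j|Z^j,W)&\ge H(K^j|U)-H(Z^j|U)\\
&\ge\sum_{uv\in N_j}\bigl(H(K_u|U)+H(K_v|U)-H(K_u\oplus K_v|U)\bigr)-\Theta\\
&\ge\mathbb E_\omega\sum_{uv\in N_j}h_uh_v-\xi p-(C_\xi+1)\Theta .
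\end{aligned}
$$
Sum over $j$, and use (4), (5) and the choice of $B$. The left side of (3) is then at least
$$\mathbb E_\omega\Bigl[\sum_v(1-h_v)+\sum_{uv\in E(\Gamma)}h_uh_v\Bigr]-\eta p/2 .$$
For fixed $\omega$, pick each vertex $v$ independently with probability $1-h_v$, and add one endpoint of every uncovered edge. This gives a vertex cover whose expected size is at most the bracket. So the bracket is at least $\tau(\Gamma)$, which proves (3). ∎

## 3. Branching programs and formulas

### 3.1 Tools

The PCP theorem [5] and the reductions of [24] give a constant gap for vertex cover in bounded-degree graphs. With a greedy edge colouring, we obtain constants $D$ and $0<\gamma<1$ for which the following problem is NP-hard.

> Given an $n$-vertex graph $G=(V,E)$, a partition of $E$ into matchings $M_1,\dots,M_D$, and $\kappa\le n$, distinguish $\tau(G)\le\kappa$ from $\tau(G)\ge\kappa+\gamma n$.

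We treat the three models together. A *device* is a branching program, a De Morgan formula or a $B_2$-formula. Its *nodes* are the non-sink nodes of the program, or the leaves (literals) of the formula. In each model, the AND or OR of two devices can be computed without additional nodes. Put
$$\mu=m\ \text{ for branching programs},\qquad \mu=\log m\ \text{ for formulas}.$$

**Lemma 5 (classical).** Every function of $m$ variables has a device with at most $(1+o(1))2^m/\mu$ nodes.

*Proof.* For De Morgan formulas this is Lupanov's theorem [21]. We recall the construction for branching programs. Let $k=\lceil2\log m\rceil$ and $w=m-2k$. Write the input as $(z',z'')$ with $z''\in\{0,1\}^k$, and split $\{0,1\}^k$ into $\lceil2^k/w\rceil$ groups of at most $w$ strings.

The program reads $z''$ and remembers only its group. It then reads $z'$ and remembers only the $w$-bit list of values of the function on that group. Finally it rereads $z''$ and outputs the correct entry. This takes at most $2^k+\lceil2^k/w\rceil2^{m-k}+2^{w+k}=(1+o(1))2^m/m$ nodes. ∎

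### 3.2 The reduction

Take $A,B$ from Theorem 3 with $\eta=\gamma/4$. Fix an integer $C\ge 12(A+3B+D+1)/\gamma$. Put
$$b=\lceil\log n\rceil,\qquad b'=\lfloor b/2+b^{2/3}\rfloor,\qquad m=Cb .$$
For each $v\in V$ and each *address* $z\in\{0,1\}^m$, choose independent uniform words $K_v(z),R_v(z)\in\{0,1\}^b$.

There are four types of *queries*. Each has a set $T\subseteq\{0,\dots,D+2\}$ and makes an assertion about an address $z$. Below, $\alpha,\beta,\rho\in\{0,1\}^b$, and inequalities between words are coordinatewise.

| Type | Parameters | $T$ | Assertion |
|---|---|---|---|
| 1 | $v,\alpha$ | $\{0,1\}$ | $K_v(z)=\alpha$ |
| 2 | $v$ and $\alpha\le\rho$, with $\rho$ of weight at most $b'$ | $\{0,2\}$ | $R_v(z)=\rho$ and $K_v(z)\wedge\rho=\alpha$ |
| 3 | $uv\in M_j$, $\alpha$ | $\{2+j\}$ | $K_u(z)\oplus K_v(z)=\alpha$ |
| 4 | $uv\in M_j$, $\alpha,\beta$ | $\{0,2+j\}$ | $K_u(z)=\alpha$ and $K_v(z)=\beta$ |

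Encode the $O(n^3)$ queries by strings $q\in\{0,1\}^\ell$, where $2^\ell=O(n^3)$ and so $\ell\le m$. Define a total function $f(q,z_0,\dots,z_{D+2})$, with each $z_a\in\{0,1\}^m$, as follows:

> $f=1$ if and only if $q$ encodes a query, all $z_a$ with $a\in T(q)$ equal one address $z$, and the assertion of $q$ holds at $z$.

Call the variables of $z_a$ *block $a$*, and those of $q$ *block $*$*. Give the blocks the constant weights
$$c_0=A+B+1,\quad c_1=A,\quad c_2=2B,\quad c_3=\dots=c_{D+2}=1,\quad c_*=\sum_{a=0}^{D+2}c_a .$$
The *cost* of a device is the total weight of its nodes. Let $\operatorname{cost}(f)$ be the least cost of a device for $f$.

The reduction outputs the function $F$ obtained from $f$ by replacing each block $a$, including $*$, with the bitwise AND of $c_a$ fresh copies. It has $O(\log n)$ variables, so its truth table is computable in polynomial time.

**The minimum size of a device for $F$ equals $\operatorname{cost}(f)$.** In one direction, replace each node of block $a$ by $c_a$ nodes. In the other, keep for each block the copy that labels the fewest nodes, and set all other copies to 1.

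Write
$$\Lambda=(A+3B)n+|E|,\qquad \sigma=b2^m/\mu .$$

### 3.3 Upper bound

**Lemma 6.** For every outcome of $K$ and $R$, $\operatorname{cost}(f)\le(\Lambda+\tau(G)+o(n))\,\sigma$.

*Proof.* A *table in block $a$* is a Boolean function of $z_a$. To *store* a word-valued function $X$ in a block, create tables for the bits of $X(z)$, for the binary digits of its weight $|X(z)|$, and for the negations of those digits. (This is the idea of Berger's code [6].) We have $X(z)=\alpha$ exactly when $X(z)\ge\alpha$ and $|X(z)|=|\alpha|$. So this test is an AND of a set of tables that depends only on $\alpha$.

Let $S$ be a minimum vertex cover. Create the following tables.

* Block 0 stores $K_v$ for $v\in S$.
* Block 1 stores $K_v$ for $v\notin S$.
* Block 2 stores $R_v$ for all $v$. For $v\notin S$, it also stores the bits of $K_v$ selected by $R_v$, truncated or padded with zeros to length $b'$. For $v\in S$, it has tables for the binary digits of $|K_v\wedge R_v|$ and their negations.
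* Block $2+j$ stores $K_u\oplus K_v$ for $uv\in M_j$.

Every assertion is an AND of tables from the blocks in its set $T$. This is immediate for types 1 and 3, and for type 2 with $v\notin S$. For type 2 with $v\in S$, test $R_v=\rho$, $K_v\ge\alpha$ and $|K_v\wedge R_v|=|\alpha|$. For type 4, some endpoint lies in $S$, say $u$. Test $K_u=\alpha$ and $K_u\oplus K_v=\alpha\oplus\beta$.

Consequently
$$f=\mathrm{Valid}\ \wedge\bigwedge_{\text{tables }g}\bigl(\neg\mathrm{sel}_g(q)\vee g\bigr).$$
Here $\mathrm{sel}_g(q)$ says that query $q$ uses $g$, and Valid says that $q$ encodes a query whose blocks agree. **Each table occurs only once.**

There are $O(nb)$ tables. Writing functions of $q$ as DNFs, Valid and all the selectors together cost $O(n^4b^2)=o(\sigma)$. The total weight of the tables is
$$b\Bigl[c_0|S|+c_1(n-|S|)+c_2\Bigl(n+\frac{n-|S|}2\Bigr)+|E|+o(n)\Bigr]=b\,(\Lambda+|S|+o(n)).$$
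Now apply Lemma 5 to each table. ∎

### 3.4 Lower bound

**Lemma 7.** One can associate with $f$ strings $W_0,\dots,W_{D+2}$, each from a fixed prefix-free set, such that:

1. for every set $T$, the strings $(W_a)_{a\in T}$ determine $f$ on all inputs in which $z_a=0^m$ for every $a\notin T$;
2. $\sum_a c_a|W_a|\le(1+3/C)\,\mu\cdot\operatorname{cost}(f)$.

*Proof.* Fix a device of minimum cost. Suppose it has $\nu$ nodes, of which $\nu_a$ are in block $a$. We describe it by a self-delimiting *skeleton* of $O(\nu)$ bits and one fixed-length *record* per node.

For a formula, the skeleton gives the tree, the gates, and the sign and block of each leaf. The record of a leaf is the index of its variable within the block, which takes $\lceil\log m\rceil$ bits.

For a branching program, the 0-edges form two trees rooted at the sinks. The skeleton gives the shapes of these trees, which takes $O(\nu)$ bits and numbers the vertices in preorder. It also gives the source and the block of each node. The record of a node is the index of its variable and the number of its 1-successor. By Lemma 6, $\nu=O(n2^m)$, so a record takes at most $m+b+O(\log m)$ bits.

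In both cases a record has at most $(1+2/C)\mu$ bits. Let $W_a$ consist of the skeleton, the records of block $*$, and the records of block $a$. The skeleton determines the length of $W_a$, so the encoding is prefix-free.

If a block is all zero, its records are not needed for evaluation. In a formula, the value of such a leaf is given by its sign. In a program, we follow the 0-edge, which is part of the skeleton. This proves the first property.

For the second, the choice of $c_*$ gives
$$\sum_ac_a|W_a|\le O(\nu)+(1+2/C)\mu\sum_ac_a(\nu_a+\nu_*)=O(\nu)+(1+2/C)\mu\operatorname{cost}(f).$$
Since $\nu\le\operatorname{cost}(f)$ and $\mu\to\infty$, the claim follows. ∎

**Lemma 8.** $\mathbb E\operatorname{cost}(f)\ge(\Lambda+\tau(G)-\gamma n/2-o(n))\,\sigma$.

*Proof.* Let $\Gamma$ consist of $b2^m$ disjoint copies of $G$, one for each address and bit position. Its $j$th matching consists of the copies of $M_j$. It has $p=nb2^m$ vertices, and $\tau(\Gamma)=b2^m\tau(G)$. View $K$ and $R$ as indexed by the vertices of $\Gamma$, and use the notation of Section 2. We apply the first property of Lemma 7 to each type of query.

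By type 1, $(W_0,W_1)$ determines $K$. Hence
$$H(W_1)\ge H(K|W_0).$$

By type 2, $(W_0,W_2)$ determines which pairs $(v,z)$ have $|R_v(z)|\le b'$, and it determines $Y$ on those pairs. By Chebyshev's inequality, the expected fraction of other pairs is $O(b^{-1/3})$. Hence $H(Y|W_0,W_2)=o(p)$, and
$$H(W_2)\ge H(Y|W_0)-o(p).$$

By types 3 and 4, $W_{2+j}$ determines $Z^j$, and $(W_0,W_{2+j})$ determines $K^j$. Hence
$$H(W_{2+j})=H(Z^j)+H(W_{2+j}|Z^j)\ge b2^m|M_j|+H(K^j|Z^j,W_0).$$

Theorem 3 with $W=W_0$ now gives
$$\sum_ac_aH(W_a)\ge b2^m\bigl(\Lambda+\tau(G)-\gamma n/4-o(n)\bigr).$$
The entropy of a prefix-free string is at most its expected length. So the left side is at most $(1+3/C)\mu\,\mathbb E\operatorname{cost}(f)$. Finally, $\Lambda+\tau(G)\le(A+3B+D+1)n$. By the choice of $C$, dividing by $1+3/C$ decreases the parenthesis by at most $\gamma n/4$. ∎

*Proof of Theorem 1.* Flipping one of the $2p$ random bits changes the truth of $O(1)$ query–address pairs. Each pair corresponds to a subcube of inputs defined by $O(m)$ literals. A device can be corrected on such a subcube with one term or one clause. So the flip changes $\operatorname{cost}(f)$ by $O(m)$. By McDiarmid's inequality, a deviation of $\gamma n\sigma/12=\Omega(p/m)$ from the mean has probability $\exp(-\Omega(p/m^4))=o(1)$.

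As the threshold, output an integer between $(\Lambda+\kappa+\gamma n/8)\sigma$ and $(\Lambda+\kappa+\gamma n/6)\sigma$. The two values of $\mu$ give $s$ and $s'$.

If $\tau(G)\le\kappa$, Lemma 6 shows that the cost is always at most the threshold. If $\tau(G)\ge\kappa+\gamma n$, Lemma 8 and concentration show that the cost exceeds $(\Lambda+\kappa+\gamma n/3)\sigma$ with probability $1-o(1)$. So $\varepsilon=\gamma/(6(A+3B+D+2))$ works. ∎

## 4. KT complexity

This section is independent of Sections 2 and 3, and reuses their letters.

Formally, $\mathrm{KT}(x)$ is the least $|d|+t$ such that, for all $i\le|x|+1$ and $\beta\in\{0,1,*\}$, the machine $U^d(i,\beta)$ accepts within $t$ steps exactly when $x_i=\beta$. Here $|x|$ is the length of $x$ and $x_{|x|+1}=*$. We use only two standard properties of the universal machine $U$ [1]:

* In $t$ steps, $U$ reads at most $t$ bits of $d$.
* $U$ simulates any fixed machine with an additive constant increase in description length and a polylogarithmic factor in time.

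### 4.1 Codes with or without a sparse basis

Dinur and Steurer [9] proved that, for every constant $c$, it is NP-hard to distinguish Label Cover instances of size $n$ (with alphabet size at most $n$) of value 1 from those of value at most $(\log n)^{-c}$. The reduction of Arora, Babai, Stern and Sweedyk [4] turns this into the following statement.

**Lemma 9.** Fix a positive integer $c$ and put $g=\lceil\log n\rceil^c$. Given a subspace $\mathcal U\subseteq\mathbb F_2^n$, a linear functional $\lambda$ on $\mathcal U$, and an integer $1\le w\le n$, it is NP-hard to distinguish:

* YES: some $u\in\mathcal U$ has $\lambda(u)=1$ and $|u|\le w$.
* NO: every $u\in\mathcal U$ with $\lambda(u)=1$ has $|u|\ge gw$.

*Proof.* Take a Label Cover instance with edge set $E$. Introduce a variable $u_{v,\alpha}$ for each vertex $v$ and label $\alpha$. Require $\sum_\alpha u_{v,\alpha}$ to have the same value, called $\lambda(u)$, for all $v$. For each edge $vv'$ with projection $\pi$ and each label $\beta$, require $u_{v',\beta}=\sum_{\alpha:\pi(\alpha)=\beta}u_{v,\alpha}$. Repeat each coordinate $\deg(v)$ times, and put $w=2|E|$. A satisfying labeling gives a YES vector.

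Conversely, suppose $\lambda(u)=1$ and $|u|<gw$. The sets $S_v=\{\alpha:u_{v,\alpha}=1\}$ are nonempty, and every edge has a satisfying pair in $S_v\times S_{v'}$. At least half of the edges have $|S_v|+|S_{v'}|\le4g$. Random labels from these sets therefore satisfy at least a $1/(8g^2)$ fraction of the edges in expectation. Now use the Dinur–Steurer theorem with exponent $2c+1$. ∎

We may assume $\lambda\ne0$, since otherwise the answer is NO. The next step turns one sparse vector into a whole sparse basis.

**Lemma 10.** From such an instance one can construct, in randomized polynomial time, linear codes $\mathcal C_0\subset\mathcal C\subseteq\mathbb F_2^m$ with $k=\dim\mathcal C\ge n^4$, $\dim\mathcal C_0\le k/2$ and $m\le2wn^4$, such that:

* in the YES case, $\mathcal C$ always has a basis of total weight at most $8kw$;
* in the NO case, with probability $1-o(1)$, every word of $\mathcal C\setminus\mathcal C_0$ has weight at least $gw$.

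*Proof.* Let $T=n^2$ and $M=n^4$. Let $B$ be a $T\times M$ matrix over $\mathbb F_2$ in which each column is, independently, the sum of six independent random unit vectors. If $j$ given columns sum to zero, their $6j$ unit vectors can be split into equal pairs. This has probability at most $(6j/T)^{3j}$. So the probability that some nonempty set of at most $g$ columns sums to zero is at most $\sum_{j\ge1}\bigl(M(6g/T)^3\bigr)^j=o(1)$.

Define
$$\mathcal C=\bigl\{(\underbrace{a,\dots,a}_{w\text{ times}},u_1,\dots,u_T):\ a\in\mathbb F_2^M,\ u_i\in\mathcal U,\ \lambda(u_i)=(Ba)_i\text{ for all }i\bigr\},$$
and let $\mathcal C_0$ be the subcode with $a=0$. Then $m=wM+Tn$, $\dim\mathcal C_0\le n^3$ and $k=M+\dim\mathcal C_0$.

In the YES case, let $u$ be the witness. Each unit vector $a$ extends to a codeword of weight at most $7w$, by taking every $u_i\in\{0,u\}$. The code $\mathcal C_0$ has a basis whose vectors are each supported on a single $u_i$, and its total weight is at most $Tn^2=M$. Together these vectors form a basis of $\mathcal C$ of total weight at most $8Mw$.

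In the NO case, take a codeword with $a\ne0$. If $|a|>g$, the copies of $a$ have weight more than $gw$. Otherwise $Ba\ne0$, so some $u_i$ has $\lambda(u_i)=1$ and weight at least $gw$. ∎

### 4.2 The string

Choose a prime $L\in[m^{12},2m^{12}]$. Let $y=(y_\ell)_{\ell\in\mathbb F_L}$ be an array whose $L$ rows are independent uniform words of $\mathcal C$.

A *point* is a pair $(\ell,j)\in\mathbb F_L\times[m]$. For $\alpha,\beta\in\mathbb F_L$, the *line* $(\alpha,\beta)$ is the set $\{(\alpha+\beta j,\,j):j\in[m]\}$. Each point lies on $L$ lines, and two distinct points lie on at most one common line. A line with $\beta=0$ is a row. Every other line meets each row at most once.

The string $x(y)$ lists the $Lm$ entries of $y$, followed by the parities of $y$ along the $L^2$ lines. We call its positions *point queries* and *line queries*. Its length is polynomial in $n$.

**Lemma 11.** There is an integer $c_0$, depending only on $U$, such that in the YES case
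$$\mathrm{KT}(x(y))\le Lk+r\ \text{ for every }y,\qquad\text{where } r=kw\lceil\log n\rceil^{c_0}.$$

*Proof.* Use the sparse basis of Lemma 10. The description contains $L$, $m$, $k$ and, for each $j\in[m]$, the list of basis vectors with a 1 in position $j$. Since $m\le2kw$, this takes $O(kw\log n)$ bits. It is followed by the $Lk$ coordinates of the rows in this basis.

An entry $y_\ell(j)$ is the XOR of the coordinates of row $\ell$ named in list $j$. A query involves at most one entry for each $j$. So it can be answered in one pass over the lists, with polylogarithmic time per item. All exponents here are independent of the constant $c$ in Lemma 9. ∎

### 4.3 A lower bound on decoding time

**Lemma 12.** Suppose every word of $\mathcal C\setminus\mathcal C_0$ has weight at least $\Delta\ge1$. Let $0.9Lk\le h\le2Lk$. Let $\mathcal D\subseteq\{0,1\}^h$ have at least $2^{h-t}$ elements, and let $d\mapsto y(d)\in\mathcal C^L$ be injective on $\mathcal D$. Suppose each query has a decision tree of depth at most $t$ that, on every $d\in\mathcal D$, outputs the corresponding bit of $x(y(d))$. Then $t>\Delta k/10^4$.

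*Proof.* Suppose $t\le\Delta k/10^4$. Since $\Delta,k\le m$, we have $t\le m^2$. Let $d$ be uniform on $\mathcal D$, and let $a=(y_\ell(d)+\mathcal C_0)_\ell$ be the list of cosets of the rows. By injectivity,
$$H(d\,|\,a)\le L\dim\mathcal C_0\le Lk/2<0.6h. \tag{6}$$
We show that $a$ can almost be recovered after erasing random bits of $d$, and that this contradicts (6).

Call the positions of $d$ *cells*. Let $Q$ be an independent uniform set of $q=\lfloor h/m^8\rfloor$ cells, and let $\rho=q/h\le m^{-8}$. Note that $q\ge m^3$, so $t=o(q)$. We define two hints that depend on $(d,Q)$.

**First hint.** For a given $d$, call a cell *heavy* if it is read by more than $m^4$ point queries or by more than $\Delta L/8$ line queries. Call it *light* otherwise. The number of heavy cells is at most
$$\frac{tLm}{m^4}+\frac{tL^2}{\Delta L/8}\le\frac Lm+\frac{8Lk}{10^4}\le\frac h{100}.$$
The first hint says which cells of $Q$ are heavy and gives their values. By subadditivity and concavity, its entropy given $Q$ is at most $q\,(h_2(0.01)+0.01)<q/10$.

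**Second hint.** For a cell $i$ and a row $\ell$, put
$$P_{i\ell}=\frac1L\,\#\{(j,\text{line}):\text{the line contains }(\ell,j)\text{ and its query reads cell }i\text{ of }d\}.$$
Then $\sum_iP_{i\ell}\le mt\le m^3$. If $i$ is light, then $P_{i\ell}\le(\Delta L/8+m)/L\le\Delta/4$.

Call row $\ell$ *bad* if $X=\sum_{\text{light }i\in Q}P_{i\ell}$ is at least $\Delta/2$. For a bad row, summing over ordered pairs,
$$\sum_{i\ne i'\in Q}P_{i\ell}P_{i'\ell}\ \ge\ X(X-\Delta/4)\ \ge\ 1/8 .$$
For fixed $d$, the left side has expectation at most $\rho^2m^6$ over $Q$. By Markov's inequality, a row is bad with probability at most $8\rho^2m^6\le8\rho/m^2$.

The second hint lists the bad rows and their contents. It has a prefix-free encoding of expected length at most
$$1+L\cdot\frac{8\rho}{m^2}\,(k+\lceil\log L\rceil+1)=o(q),$$
where we used $q\ge0.9\rho Lk$.

**Given $Q$, the two hints and $d_{\bar Q}$ determine $a$.** Let $d,d'\in\mathcal D$ agree outside $Q$ and have the same hints. They differ only in cells of $Q$ that are light for $d$. So any query with different answers on $d$ and $d'$ reads such a cell when run on $d$.

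Let $e=y(d)+y(d')$. The point queries show that $|e|\le m^4q\le2Lk/m^4\le L/2$. Hence each point in the support of $e$ lies on at least $L/2$ lines that contain no other point of the support. Each such line has different parities in $y(d)$ and $y(d')$, so its query reads a light cell of $Q$.

It follows that a row with $|e_\ell|\ge\Delta$ is bad for $d$. But the second hint forces $e_\ell=0$ on bad rows. So every $e_\ell$ has weight less than $\Delta$, and therefore lies in $\mathcal C_0$. Thus $d$ and $d'$ have the same $a$.

**Conclusion.** We have shown that $\mathbb E_QH(a\,|\,d_{\bar Q})\le q/10+o(q)$. Also, $H(d_Q|d_{\bar Q})\ge(h-t)-(h-q)=q-t$ for every $Q$. Hence
$$\mathbb E_QH(d_Q\,|\,d_{\bar Q},a)\ \ge\ q-t-q/10-o(q)\ \ge\ 0.8q .$$
Expand $H(d|a)$ by the chain rule, taking the cells in a uniformly random order. The expected terms are nonincreasing, as in Han's inequality, and the last $q$ of them sum to at least $0.8q$. Hence $H(d|a)\ge0.8h$, which contradicts (6). ∎

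*Proof of Theorem 2.* Apply Lemma 9 with $c=c_0+1$, and then Lemma 10. Output $x(y)$ and $\theta=Lk+r$. Lemma 11 handles the YES case.

In the NO case, assume that the conclusion of Lemma 10 holds, and put $\Delta=gw$. For large $n$ we have $4r\le\Delta k/10^4\le m^2$. We claim that $\mathrm{KT}(x(y))\le\theta$ for less than a $2^{-r}$ fraction of the $2^{Lk}$ arrays $y$.

Suppose not. For each such $y$, fix a description $d$ and a time bound $t'$ with $|d|+t'\le\theta$. The pair $(d,t')$ determines $y$. Fewer than $2^{Lk-3r}(\theta+1)\le2^{Lk-r-1}$ of these pairs have $|d|<Lk-3r$, because $r\ge n^4$ and $\theta$ is polynomial in $n$. All the others satisfy
$$Lk-3r\le|d|\le Lk+r\qquad\text{and}\qquad t'\le4r.$$
So a single value $(h,t')$ of $(|d|,t')$ is shared by at least
$$2^{Lk-r-1}/(4r+1)^2\ \ge\ 2^{h-4r}$$
arrays. Let $\mathcal D$ be the set of their descriptions. Running $U^d(i,1)$ for $t'$ steps is a decision tree of depth at most $4r$ for the $i$th bit of $x(y)$. Lemma 12 with $t=4r$ gives $4r>\Delta k/10^4$, a contradiction. ∎

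## 5. What remains open

Neither argument applies to general circuits. A circuit can route any block of variables into one shared table, so Lemma 7 has no direct analogue. Circuit size is also not known to the additive precision that Section 4 needs. NP-hardness of MCSP remains open, as do deterministic reductions and larger approximation gaps for the three problems treated here.
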